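\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathcal B}
\newcommand{\RR}{\mathcal R}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Absolute continuity at arbitrary flux]{Absolute continuity of the spectrum of the two-dimensional magnetic Schr\"odinger operator with a typical periodic potential at arbitrary flux}
\author{Claude}
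\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Schr\"odinger operator of a charged particle in the plane in a uniform magnetic field and a periodic electric field. We prove that for every value of the flux, rational or irrational, and for a typical potential, the whole spectrum is absolutely continuous. The potential may be continuous, finitely smooth or analytic, and ``typical'' holds both in the sense of Baire category and in the sense of prevalence. No small parameter and no arithmetic condition are used. The proof rests on a classification of the energies by means of complex quasimomenta, which gives an exact quantum counterpart of the drift vector of the averaged classical motion. Near an energy with a drift vector the spectrum is absolutely continuous. For a typical potential only countably many points of the spectrum have no drift vector, and none of them is an eigenvalue.
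\end{abstract}

\maketitle

The spectrum of a Bloch electron in a uniform magnetic field depends delicately on the flux through the elementary cell. For rational flux it can be studied by magneto-Bloch theory. For irrational flux there is no such theory, and the usual picture comes from the isotropic Harper operator, whose spectrum is a Cantor set of measure zero \cite{HeS,AK}. We show that, as far as the spectral type is concerned, this picture is the exception.

\section{Statement of the problem and summary of the results}

\subsection{The operator and the classes of potentials}
Let $B>0$, let $\Gamma\subset\R^2$ be a lattice with cell $\Omega$, and let $V$ be a real continuous $\Gamma$-periodic function. We consider in $L^2(\R^2)$ the operator
\[
H_V=\Pi^2+V,\qquad \Pi=(-i\partial_1+Bx_2,\,-i\partial_2).
\]
It commutes with the magnetic translations $T_\gamma u(x)=e^{-iB\gamma_2x_1}u(x-\gamma)$, $\gamma\in\Gamma$. The \emph{flux} is $\eta=B|\Omega|/2\pi$. The operator of Br\"uning, Dobrokhotov and Pankrashkin \cite{BDP} is $\frac12h^2H_V$ with $B=1/h$ and $V=2\varepsilon v/h^2$.

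By $\BB$ we denote any one of the following Banach spaces of real $\Gamma$-periodic functions:
\begin{itemize}
\item the space $C^r$, $r=0,1,2,\dots$;
\item the space $C^\omega_\sigma$ of functions holomorphic in $|\Im x|<\sigma$ and continuous up to the boundary, with the supremum norm.
\end{itemize}
Trigonometric polynomials are dense in $\BB$. A Borel set $S\subset\BB$ is \emph{shy} if some compactly supported probability measure on $\BB$ vanishes on all translates of $S$. Shy sets have no interior points, countable unions of them are shy, and their complements are called \emph{prevalent} \cite{HuSY}. We call a set \emph{negligible} if it is covered by countably many closed shy sets. Its complement is then both residual and prevalent.

\subsection{The main theorem and earlier work}
\begin{theorem}\label{main}
For every $B>0$, every lattice $\Gamma$, and every $V\in\BB$ outside a negligible set, the spectrum of $H_V$ is purely absolutely continuous.
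\end{theorem}

For rational $\eta$ the singular continuous spectrum is always empty, and only eigenvalues have to be excluded. This was done for generic continuous potentials by Klopp \cite{Kl}, and in Sobolev spaces and $C^r$ by Danilov \cite{Da}. There are nonconstant potentials with eigenvalues \cite{Da2}.

For irrational $\eta$ the earlier results known to us concern asymptotic regimes. In \cite{BDP} the spectral series are constructed up to power errors in $h$ and $\varepsilon$, which do not determine the spectral type. Helffer and Sj\"ostrand \cite{HeS} treat models with fourfold symmetry for special fluxes. Closest to Theorem~\ref{main} is the work of Dinaburg, Sinai and Soshnikov \cite{DSS}. They construct the generalized eigenfunctions in the low Landau bands for Diophantine flux and for weak potentials close to a function of one variable. Theorem~\ref{main} covers all energies, all fluxes and potentials of any size.

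\subsection{Drift energies and critical energies}
For $y\in\R^2$ let $H_{V,y}=(\Pi+iy)^2+V$ on the domain of $H_0$. Formally this is $e^{y\cdot x}H_Ve^{-y\cdot x}$. We call the closed set
\[
\mathcal A(E,V)=\{y\in\R^2:\ E\in\spec H_{V,y}\}
\]
the \emph{amoeba} of the energy $E\in\R$. The energy is \emph{degenerate} if $\mathcal A(E,V)=\R^2$. A non-degenerate energy is never an eigenvalue (subsection~\ref{ss:red}).

\begin{theorem}\label{lines}
Let $\eta$ be irrational and let $E\in\spec H_V$ be non-degenerate. Near the origin, $\mathcal A(E,V)$ is a nonempty finite union of straight lines through the origin, each orthogonal to a nonzero vector of $\Gamma$.
\end{theorem}

\begin{defin}
If there is exactly one such line, $\{y\cdot d=0\}$ with $d\in\Gamma$ primitive, we call $E$ a \emph{drift energy} and $\pm d$ its \emph{drift vector}. If there are several lines, we call $E$ \emph{critical}.
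\end{defin}

The name is taken from \cite{BDP}. There the open trajectories of the averaged motion advance by a lattice vector $\pm d$ in each period, so the weight $e^{y\cdot x}$ grows or decays along them exactly when $y\cdot d\neq0$.

\begin{theorem}\label{ac}
Let $\eta$ be irrational and let $V$ be any continuous periodic potential. The spectrum of $H_V$ is purely absolutely continuous in a neighborhood of each drift energy.
\end{theorem}

\begin{theorem}\label{typ}
Outside a negligible subset of $\BB$, the operator $H_V$
\begin{itemize}
\item[(a)] has no degenerate energies;
\item[(b)] has at most countably many critical energies, if $\eta$ is irrational.
\end{itemize}
\end{theorem}

These results imply Theorem~\ref{main}. By Theorem~\ref{typ}(a) there are no eigenvalues, which settles the rational case (see \cite{Da}). In the irrational case the singular part of $H_V$ is carried by the critical energies, by Theorem~\ref{ac}. They form a countable set without eigenvalues, so the singular part vanishes.

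\subsection{Structure of the paper and origin of the methods}
Section~\ref{s2} reduces the problem to a matrix operator on a lattice. Theorems~\ref{lines}, \ref{ac}, \ref{typ}(a) and \ref{typ}(b) are proved in Sections~\ref{s3}, \ref{s4}, \ref{s5} and \ref{s6}, in this order. Three auxiliary lemmas are placed in the Appendix.

The overall plan, to classify the energies by complexification and to show that the critical ones are exceptional, is modelled on Avila's global theory \cite{Av}. Amoebas and their convex complementary components are taken from the commutative theory \cite{FPT}; for their use in band theory see \cite{WSW}. Section~\ref{s3} depends on the theorems of Avila, Jitomirskaya and Sadel \cite{AJS}. Finite-dimensional center dynamics for operators of infinite range is due to Ge and Jitomirskaya; see \cite{GJY} and also \cite{LWYZ}.

Theorem~\ref{ac} is a statement about the density of states. For scalar one-dimensional quasiperiodic operators, absolute continuity of this measure was studied in \cite{AD,Av2,GS,GJZ,LWYZ}. From this literature we use two ideas. One is to count zeros of determinants in a strip \cite{GS,HaS}. The other is to discard exceptional energies by H\"older continuity \cite{GS,HSY}. We need neither localization nor almost reducibility. The large complex quasimomenta in Section~\ref{s5} follow Danilov \cite{Da}, and the use of the curvature of the magnetic field in Lemma~\ref{A3} is in the spirit of \cite{Kl}.

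\subsection{Notation}
\begin{itemize}
\item $x$ is the position, $y$ the imaginary quasimomentum, and $\theta$ a phase in $\R/2\pi\Z$;
\item $z=E+is$ is the spectral parameter;
\item $\mu(X)=\operatorname{Tr}1_\Omega1_X(H_V)1_\Omega$ is the density of states;
\item $\Gamma^*$ is the dual lattice, so that $V=\sum_{k\in\Gamma^*}\hat V(k)e^{ik\cdot x}$;
\item $D(E,t)$ is the disc with center $E$ and radius $t$.
\end{itemize}
By magnetic periodicity, $\mu(X)=0$ if and only if $1_X(H_V)=0$. So $\mu$ determines the spectral type.

\section{Reduction to a lattice problem}\label{s2}

\subsection{Twisted Laurent series}\label{ss:series}
Fix $\alpha\in\R$. We consider series $a=\sum_{n\in\Z^2}a_nU_n$ with $N\times N$ matrix coefficients and with the rules
\begin{equation}\label{prod}
U_nU_m=e^{i\alpha(n_1m_2-n_2m_1)/2}U_{n+m},\qquad U_n^*=U_{-n}.
\end{equation}
They act on $\ell^2(\Z;\C^N)$ by
\[
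(a(\theta)\psi)(j)=\sum_l\hat a_l(\theta+j\alpha)\psi(j-l),\qquad
\hat a_l(\theta)=\sum_m a_{(m,l)}e^{im(\theta-l\alpha/2)}.
\]
The norm $\|a\|=\sup_\theta\|a(\theta)\|$ satisfies $|a_n|\le\|a\|\le\sum|a_n|$. The completion is a $C^*$-algebra with the faithful trace
\[
\tau(a)=\tr a_0=\frac1{2\pi}\int_0^{2\pi}\tr a(\theta)(0,0)\,d\theta .
\]
In particular, one-sided invertibility implies invertibility.

Put $a^y=\sum e^{n\cdot y}a_nU_n$, so that $a^y(\theta)=e^{y_2j}a(\theta-iy_1)e^{-y_2j}$. Suppose that this series converges absolutely for $y$ in a convex open set $\mathcal D$. A \emph{chamber} is a connected component of the set of $y\in\mathcal D$ for which $a^y$ is invertible.

The map $y\mapsto a^y$ is holomorphic in $\mathcal D+i\R^2$, and imaginary shifts are automorphisms. Hence in each chamber $(a^y)^{-1}=b^y$ for a single series $b$, which converges absolutely there. The set where $b$ converges absolutely is convex, and $b$ inverts $a$ at all its points in $\mathcal D$. Therefore \emph{chambers are convex, and different chambers have different series $b$}. For any series $c$ converging in $\mathcal D$, the number $\tau((a^y)^{-1}c^y)=\tr(bc)_0$ is constant in each chamber.

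\begin{lemma}\label{convex}
If there is a chamber, then $F(y)=\tau\log|a^y|$ is finite and continuous in $\mathcal D$ and affine in each chamber.
\end{lemma}
\begin{proof}
We use Brown's argument \cite{Br}. For a holomorphic family $a$ with derivative $a'$,
\[
\partial\bar\partial\,\tau\log(a^*a+\eps)=\eps\,\tau\big((a^*a+\eps)^{-1}a'^*(aa^*+\eps)^{-1}a'\big)\ge0 .
\]
So $F$ is a decreasing limit of plurisubharmonic functions independent of $\Im y$. Hence it is convex. Being finite at one point, it is finite and continuous. In a chamber the derivative $\partial_{y_j}F=\Re\tau((a^y)^{-1}\partial_{y_j}a^y)$ is constant.
\end{proof}

\subsection{The reduced operator}\label{ss:red}
Fix $R\in\mathbb N$, and let $|y|,|z|,\|V\|_\infty<R$. Put $\Lambda=R^2+2R+2$ and divide $\Omega$ into small parallelograms. On each of them the Neumann realization of $\Pi^2$ has compact resolvent. So it becomes $\ge\Lambda$ after adding $2\Lambda$ times a suitable finite rank orthogonal projection with range in $C_0^\infty$. Let $\phi_1,\dots,\phi_N$ be the union of orthonormal bases of these ranges. Define $J:\ell^2(\Gamma;\C^N)\to L^2(\R^2)$ by
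\[
J\xi=\sqrt{2\Lambda}\sum_{\gamma,i}\xi_i(\gamma)T_\gamma\phi_i,\qquad J_y=e^{y\cdot x}Je^{-y\cdot\gamma}.
\]
Neumann bracketing gives $H_0+JJ^*\ge\Lambda$. If the parallelograms are small enough, then $\|J_yJ_{-y}^*-JJ^*\|\le1$. Hence $H_{V,y}+J_yJ_{-y}^*-z$ has real part $\ge1$ and a bounded inverse $\RR_y$. We write $\RR=\RR_0$ and put
\[
a=a(z,V)=1-J^*\RR J .
\]

This operator commutes with the magnetic translations of $\ell^2(\Gamma;\C^N)$. Choose a basis of $\Gamma$ and use the dual coordinates for $y$. Then $a$ is a series as above, with $\alpha=\pm2\pi\eta$, acting in the regular representation. It is self-adjoint for real $z$, and then $(a^y)^*=a^{-y}$. Analytic continuation from imaginary $y$ gives $a^y=1-J_{-y}^*\RR_yJ_y$. So the series converges for $|y|<R$ and is analytic in $(z,V)$.

The operator $H_{V,y}-z$ is invertible if and only if $a^y$ is, and then
\begin{equation}\label{wood}
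\begin{aligned}
(H_{V,y}-z)^{-1}&=\RR_y+\RR_yJ_y(a^y)^{-1}J_{-y}^*\RR_y,\\
(a^y)^{-1}&=1+J_{-y}^*(H_{V,y}-z)^{-1}J_y .
\end{aligned}
\end{equation}
Since $\RR^{-1}J$ is bounded and $J^*J=2\Lambda$, the operator $\RR J$ is bounded below. So for real $z$
\begin{equation}\label{mono}
a':=\partial_za=-J^*\RR^2J\le-c<0 .
\end{equation}

Put
\[
g(z)=\tau\big(a(z)^{-1}a'(z)\big).
\]
For $y=0$ the last term in the first line of \eqref{wood} has trace per unit cell $-g(z)$. The trace per unit cell of $\Im\RR$ is $O(s)$. Taking imaginary parts, we find
\begin{equation}\label{mug}
\mu[E-s,E+s]\le Cs\,\big(1+|g(E+is)|\big).
\end{equation}

Finally, let $H_Vu=Eu$ with $0\ne u\in L^2$. Then $u=\RR JJ^*u$, so $J^*u$ is a nonzero element of $\ker a$, and $F(0)=-\infty$. This holds for all large $R$. By Lemma~\ref{convex}, \emph{every eigenvalue is a degenerate energy}.

\subsection{Example: the Harper operator}
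Let $\lambda>0$, let $\alpha/2\pi$ be irrational, and let
\[
a=U_{(1,0)}+U_{(-1,0)}+\lambda\big(U_{(0,1)}+U_{(0,-1)}\big)-E
\]
be non-invertible. The formula for the complexified Lyapunov exponent in \cite{Av} gives $F(y)=\max(|y_1|,\log\lambda+|y_2|)$. Near the origin the amoeba is a coordinate axis if $\lambda\ne1$, and the pair of diagonals if $\lambda=1$. So only the isotropic model is critical. This example is not used below.

\section{Classification of the energies}\label{s3}

We prove Theorem~\ref{lines}. Take $R$ so large that $a=a(E,V)$ has a chamber. It contains a nonzero point with rational direction. After a change of the basis of $\Gamma$ this point is $(0,Y)$, $Y>0$. By symmetry, $a^y$ is invertible at $y=(y_1,\pm Y)$ for all small $y_1$.

\subsection{A finite-dimensional cocycle}
Let $\mathcal H_\pm=\{\psi:e^{\pm Yj}\psi\in\ell^2\}$ and $\mathcal H=\{\psi:e^{-Y|j|}\psi\in\ell^2\}$. For $\theta$ in a strip around $\R$, the operator $a(\theta)$ has inverses $G_\pm(\theta)$ on $\mathcal H_\pm$. So $G_+1_{j<0}+G_-1_{j\ge0}$ is a right inverse on $\mathcal H$. The corresponding projection onto $\mathcal K_\theta=\ker a(\theta)\subset\mathcal H$ is
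\[
G_+[a(\theta),1_{j<0}]+G_-[a(\theta),1_{j\ge0}] .
\]
The commutators have matrix elements $O(e^{-Y'(|j|+|j'|)})$ with $Y'>Y$. So this projection is compact and has finite rank. It is holomorphic and periodic in $\theta$.

Thus $\mathcal K_\theta$ is a holomorphic vector bundle over an annulus, and it is trivial \cite[\S30]{Fo}. The shift $\psi\mapsto\psi(\cdot+1)$ maps $\mathcal K_\theta$ onto $\mathcal K_{\theta+\alpha}$. In a trivialization it becomes an analytic cocycle $A(\theta)\in GL(m,\C)$.

Let $L_1(t)\ge\dots\ge L_m(t)$ be the Lyapunov exponents of $A(\cdot+it)$. We use the following facts \cite[Theorems 1.2--1.4]{AJS}. The $L_i$ are continuous. There is $t_0>0$ such that they are affine, with rational slopes, on each of the intervals $0<\pm t<t_0$. For such $t$, every gap $L_i(t)>L_{i+1}(t)$ gives a continuous invariant splitting.

\subsection{Location of the amoeba}
Let $0<|y_1|<t_0$ and $|y_2|<Y$, and suppose that $-y_2$ differs from all $L_i(-y_1)$. We claim that $a^y$ is invertible.

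Otherwise there are phases $\theta_p$ and unit vectors $\phi_p$ with $\|a^y(\theta_p)\phi_p\|\le1/p$. Fix a small $\eps>0$ and put $\|\phi\|_j=\|e^{-\eps|\cdot-j|}\phi\|$. Since $\sum_j\|\phi\|_j^2=C_\eps\|\phi\|^2$, there is $j$ with
\[
0<\|\phi_p\|_j^2+p^2\|a^y(\theta_p)\phi_p\|_j^2\le2C_\eps|\phi_p(j)|^2 .
\]
Translate $j$ to $0$, normalize, and pass to a limit. We get $\theta\in\R$ and $\phi\ne0$ with $a^y(\theta)\phi=0$ and $e^{-\eps|j|}\phi\in\ell^2$. Then $e^{-y_2j}\phi$ lies in $\mathcal K_{\theta-iy_1}$, and its $n$th iterate under the cocycle is $O(e^{-y_2n+\eps|n|})$ for all $n\in\Z$.

On the other hand, the bundle splits continuously into a part with exponents $>-y_2$ and a part with exponents $<-y_2$. By unique ergodicity the corresponding growth estimates are uniform in $\theta$ \cite{Fu}. For small $\eps$ this excludes such a vector, and the claim follows.

So in a small disc the amoeba is contained in finitely many rays from the origin with rational slopes. Suppose that a point of such a ray is not in the amoeba. Then the two adjacent sectors lie in one chamber, and by convexity so does the whole open ray. This cannot happen for all rays, because the origin would then lie in a chamber. The remaining rays form a set symmetric under $y\mapsto-y$. This proves Theorem~\ref{lines}. \qed

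\section{Absolute continuity near a drift energy}\label{s4}

\subsection{The setting}
Let $E_0$ be a drift energy. Choose the basis of $\Gamma$ so that its line is $y_1=0$. There is $\delta\in(0,1)$ such that $a(z)^y$ converges for $|y|_\infty\le4\delta$, and $a(E_0)^y$ is invertible when $|y|_\infty\le2\delta$ and $y_1\ne0$.

A small number $\kappa>0$ will be fixed in subsection~\ref{ss:match}. By compactness and \eqref{mono}, there is a small disc $D$ centered at $E_0$, depending on $\kappa$, such that for $z=E+is\in\overline D$
\begin{gather}
a(z)^y\ \text{is invertible if }\ \kappa/2\le|y_1|\le2\delta,\ |y_2|\le2\delta,\label{inv}\\
\Im a(z)\le-cs,\qquad\|a(z)^{-1}\|\le C/s\quad\text{if }s>0.\label{diss}
\end{gather}
Let $I$ be the real diameter of the concentric disc which is four times smaller. The constants $C,c$ do not depend on $\kappa$, while $C_\kappa$ may. The bounds for the inverse series near $|y_1|=\delta$ are independent of $\kappa$.

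Below, $p/q$ is a continued fraction convergent of $\alpha/2\pi$, and $q_+$ is the next denominator. Thus
\[
h_q:=|q\alpha-2\pi p|\le2\pi/q_+ .
\]
All statements are made for $q$ sufficiently large, depending on the fixed parameters.

We shall prove that $|g'(E+is)|\le s^{-1/2}$ for $\mu$-almost every $E\in I$ and all small $s$. Two approximations are needed. The first covers $s$ from $e^{-cq}$ up to a negative power of $q$. The second covers smaller $s$, down to a large negative power of $q_+$. It matters only when $q_+$ is exponentially large in $q$.

\subsection{Local inverses}
Let $e_j:\ell^2(\Z;\C^N)\to\C^N$ be the evaluation at the site $j$.

\begin{lemma}\label{rows}
There is an integer $\nu\ge1$, independent of $\kappa$, with the following property. Let $10\nu\kappa\le\beta\le\delta/16$ and $z\in D$. For all $\theta$ outside a set $X$ of measure at most $Cqe^{-\beta q/(20\nu)}$, there is a row $r:\ell^2\to\C^N$ supported in $|j|\le q/8$ with
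\[
\|r\|\le C_\kappa e^{\beta q},\qquad\|r\,a(\theta)-e_0\|\le C_\kappa e^{-\delta q/16}.
\]
\end{lemma}
\begin{proof}
Represent $\Z/q\Z$ by the integers in $(-q/2,q/2]$, with cyclic distance $d$. Put
\[
M_a(\theta)(j,i)=\sum_{l\equiv j-i\ (q)}\hat a_l(\theta+j\alpha).
\]
Let $|\Im\theta|\in\{\kappa,\delta\}$, and let $b$ be the inverse series given by \eqref{inv}. Reducing $j-l$ modulo $q$ changes the phase $(j-l)\alpha$ by at most $|l|h_q$ modulo $2\pi$. Therefore $M_aM_b=1+O(C_\kappa h_q)$ in the algebra norm $\max_j\sum_i|M(j,i)|e^{\delta d(j,i)}$. So on these four lines
\[
|M_a^{-1}(j,i)|\le C_\kappa e^{-\delta d(j,i)} .
\]
The argument principle on $|\Im\theta|=\delta$ shows that $\det M_a$ has at most $\nu q$ zeros per period, with $\nu$ independent of $\kappa$. Let $t_k$ be the real parts of those in $|\Im\theta|<\kappa$, counted with multiplicity.

The Green function of this strip with pole $w$, at a real point $\theta$, equals $-\log|\tanh(\pi(w-\theta)/4\kappa)|$. It is at most $\varphi(\theta-\Re w)$, where
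\[
\varphi(t)=\log\coth\frac{\pi|t|}{4\kappa},\qquad\int_\R\varphi=\pi\kappa .
\]
By the maximum principle, for real $\theta$,
\begin{equation}\label{maxp}
|M_a(\theta)^{-1}(j,i)|\le C_\kappa e^{u(\theta)-\delta d(j,i)},\qquad
u(\theta)=\sum_k\sum_{m\in\Z}\varphi(\theta-t_k+2\pi m).
\end{equation}

Let $X$ be the set where $u(\theta+j\alpha)>\beta q$ for all $|j|\le q/8$. The points $j\alpha+2\pi m$ with such $j$ are $\pi/q$-separated. So for each $k$, all the terms $\varphi(\theta+j\alpha-t_k+2\pi m)$ except two add up to at most $\kappa q$. Each of the remaining two is at most $\log(C/d_k(\theta))$, where $d_k$ is the distance to a set of at most $q$ points of the circle. The mean of $\log(C/d_k)$ over $X$ is at most $\log(Cq/|X|)$. Summing over $j$ and averaging over $X$, we get
\[
\tfrac15q\cdot\beta q\le\nu q\big(\kappa q+2\log(Cq/|X|)\big).
\]
This gives the bound on $|X|$.

If $\theta\notin X$, choose $|j_0|\le q/8$ with $u(\theta+j_0\alpha)\le\beta q$. Take the row of $M_a(\theta+j_0\alpha)^{-1}$ with index $-j_0$. Discard its entries at distance $>q/8$ from $-j_0$, and translate it by $j_0$. The rows of $M_a$ and of $a$ with indices $|i|\le q/4$ differ by $O(e^{-\delta q/4})$. By \eqref{maxp} the total error is at most $C_\kappa e^{(\beta-\delta/8)q}$.
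\end{proof}

We increase $\nu$, if necessary, so that it also bounds the number of zeros in subsection~\ref{ss:long}. We assume $160\nu\kappa\le\delta$ and put $\chi=1/(50\nu)$.

\begin{cor}\label{holder}
Fix $\eps\in[20\nu\kappa,\delta/8]$ and put $s=e^{-\eps q}$. Then $\mu[E-s,E+s]\le s^\chi$ for all $E\in I$.
\end{cor}
\begin{proof}
Take $\beta=\eps/2$ and $z=E+is$. We have $e_0a^{-1}=r-(ra-e_0)a^{-1}$. So $s\|e_0a(\theta)^{-1}\|$ is at most $C_\kappa s^{1/2}$ outside $X$, and at most $C$ on $X$. Integrate over $\theta$ and use \eqref{mug}.
\end{proof}

\subsection{Approximation by finite intervals}
\begin{prop}\label{short}
There are $c_1\in(0,\delta)$, independent of $\kappa$, and sets $\Sigma_q\subset\C$ of at most $Cq^4$ points with the following property. If $E\in I$, $t\le1/q$ and $\dist(E,\Sigma_q)\ge t$, then
\[
|g'(E+is)|\le Cq^4t^{-2}\qquad\text{for }e^{-c_1q}\le s\le t/4 .
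\]
\end{prop}
\begin{proof}
Keep in $a(z)$ only the terms with $|n|_\infty\le q$, and replace the coefficients by their Taylor polynomials of degree $q$ at $E_0$. The result $\tilde a$ differs from $a$ by $O(e^{-\delta q})$, together with its $z$-derivatives, if $D$ is small. It is self-adjoint for real $z$ and satisfies \eqref{diss}. So do its restrictions $M_\Delta$ to intervals $\Delta\subset\Z$. For $s>0$ put
\[
v_{\Delta,j}=M_\Delta^{-1}e_j^*,\qquad f_{\Delta,j}=\tr e_j\tilde a'v_{\Delta,j}.
\]
Then $\sum_{j\in\Delta}f_{\Delta,j}=\partial_z\log\det M_\Delta$.

Let $\Delta_0=[-8q,8q]$, $\Delta_-=[-8q,8q-1]$, $\Delta_+=\Delta_-+1$, and
\[
\psi(z)=\frac1{2\pi}\int_0^{2\pi}\partial_z\log\frac{\det M_{\Delta_0}}{\det M_{\Delta_-}}\,d\theta .
\]
By translation covariance, $\psi$ is the mean over $\theta$ of
\begin{equation}\label{tele}
f_{\Delta_0,0}+\sum_{j<0}(f_{\Delta_0,j}-f_{\Delta_-,j})+\sum_{j>0}(f_{\Delta_0,j}-f_{\Delta_+,j}).
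\end{equation}

Apply Lemma~\ref{rows} with $\beta=\delta/16$ at all sites of $\Delta_0$. Outside a set of $\theta$ of measure $e^{-cq}$, every site $i$ has a row $r_i$ supported within $q/8$ of $i$ and satisfying $\|r_i\tilde a-e_i\|\le e^{-cq}$. For $j\le0$ and $2q\le i\le6q$ we have $r_i\tilde av_{\Delta_0,j}=0$. Hence $|v_{\Delta_0,j}(i)|\le Ce^{-cq}/s$.

Cut $v_{\Delta_0,j}$ off at $4q$. Since $\tilde a$ has range $q$, the result solves $M_\Delta v=e_j^*$ up to $Cqe^{-cq}/s$, both for $\Delta=\Delta_0$ and for $\Delta=\Delta_-$. So the terms of the first sum in \eqref{tele} are $O(qe^{-cq}s^{-2})$. The second sum is treated in the same way. Cutting on both sides compares $f_{\Delta_0,0}$ with $f_{\Z,0}$. On the exceptional set of $\theta$ every term is $O(1/s)$. Altogether
\begin{equation}\label{gpsi}
|g(z)-\psi(z)|\le e^{-c_2q}s^{-2},
\end{equation}
where $c_2>0$ is independent of $\kappa$.

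Each of the two determinants is a Laurent polynomial in $w=e^{i\theta}$ and a polynomial in $z$, of degrees at most $Cq^2$. Let $\Sigma_q$ be the union of the two sets given by Lemma~\ref{A1}. In $D(E,t)$ a determinant has the form $c(z)w^m\prod(w-w_i(z))$. For $s>0$ no root lies on the unit circle, and the mean of the logarithmic $z$-derivative equals
\[
c'/c+\sum_{|w_i|>1}w_i'/w_i .
\]
So $\psi$ continues from the upper half-disc to $D(E,t/2)$, and $|\psi|\le Cq^4/t$ there. Cauchy's estimates for $\psi$ and for \eqref{gpsi} give
\[
|g'(E+is)|\le Cq^4t^{-2}+Ce^{-c_2q}s^{-3}.
\]
Take $c_1=\min(c_2,\delta)/4$.
\end{proof}

\subsection{Approximation by rational flux}\label{ss:long}
\begin{prop}\label{long}
There are $A_0,\eps_0>0$, independent of $\kappa$, with the following property. Fix $m\ge3$ and $\eps\in[4\nu\kappa,\eps_0]$, and put $\rho=e^{-\eps q}$. There is a set $\Sigma_q'\subset\C$ of at most $Cq^2$ points such that, if $E\in I$ and $\dist(E,\Sigma'_q)\ge\rho$, then
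\[
|g(E+is)|+|g'(E+is)|\le s^{-1/2}\qquad\text{for }q_+^{-m}\le s\le\rho^{A_0m}.
\]
\end{prop}

The idea is that, for most energies, the waves moving along $d$ and along $-d$ are separated in the variable $q\theta$. We absorb each kind in turn, which factorizes $a$ up to a very small error. Each factor is invertible after a one-sided complex shift.

\begin{proof}
\emph{Step 1. Bloch matrices.} Keep the coefficients of $a$, but use $\alpha'=2\pi p/q$ in \eqref{prod}. Let $M(\theta,k,z)$ be the restriction of $a(z)^{(0,ik)}(\theta)$ to $q$-periodic sequences. The norm of a series for the parameter $\alpha'$ is the maximum of the norms of these matrices over real $\theta,k$. The determinant of $M$ has period $2\pi/q$ in $\theta$ and in $k$.

Products of exponentially decaying series change by $O(|\alpha-\alpha'|)$. So by \eqref{inv}
\[
\|M^{-1}\|\le C_\kappa\quad\text{for }\kappa\le|\Im\theta|\le\delta,\ |\Im k|\le\delta ,
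\]
and the bound is independent of $\kappa$ on $|\Im\theta|=\delta$. Property \eqref{diss} also persists for real $\theta,k$. Indeed, for small $c$ the element $-a'(E_0)-c$ is the square of a self-adjoint exponentially decaying series, so \eqref{mono} persists.

By the argument principle, $\det M$ has a constant number, at most $\nu$, of zeros in the variable $\zeta=e^{iq\theta}$ in the annulus $|\Im\theta|<\kappa$. They satisfy $|\zeta|\le\rho^{-1/4}$. Let $P(\zeta,k,z)$ be the monic polynomial with these zeros. Its coefficients are holomorphic, $2\pi/q$-periodic in $k$, and $O(\rho^{-1/4})$. The maximum principle for $PM^{-1}$ gives
\begin{equation}\label{PM}
\|M^{-1}\|\le\rho^{-1/2}/|P|\qquad(|\Im\theta|\le\kappa).
\end{equation}
From now on $k$ is real. By \eqref{diss}, for $\Im z>0$ all roots satisfy $|\log|\zeta||\ge cq\Im z$.

\emph{Step 2. Separation of the roots.} Average the coefficients of $P$ over $k$, and replace them by their Taylor polynomials of degree $q$ at $E_0$. Near $I$ they change by $O(\rho^{-1/4}(e^{-\delta q}+2^{-q}))$. Call the new polynomial $\tilde P(\zeta,z)$ and its roots $\zeta_i(z)$. If $\eps_0$ is small, every root of $P$ is within $\rho^5$ of a root of $\tilde P$, and conversely.

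Let $\Sigma_q'$ be given by Lemma~\ref{A1} for
\[
\tilde P(w,z)\prod_{i,j}\big(w-\zeta_i(z)+\zeta_j(z)\big),
\]
which is a polynomial of degree at most $Cq$. In $D(E,\rho/2)$ the $\zeta_i$ are holomorphic. Each $\zeta_i$ and each difference $\zeta_i-\zeta_j$ either vanishes identically or has logarithmic derivative $O(q/\rho)$.

At $z_0=E+i\rho^2$ the roots of $P$ and of $\tilde P$ are at distance $\ge\rho^2$ from the unit circle. Call $\zeta_i$ \emph{inner} or \emph{outer} according to its position at $z_0$. By the bound on logarithmic derivatives, inner and outer roots stay $\rho^2$ apart throughout $D(E,2\rho^2)$. Let $Z_+$ and $Z_-$ be the sets of values at $E$ of the inner and of the outer roots. Then $\dist(Z_+,Z_-)\ge\rho^2$.

Put $D^+=D(E,\rho^5)\cap\{\Im z>0\}$. Follow a root of $P$ along the segment from $z_0$ to $z\in D^+$. It cannot cross the unit circle, and it cannot pass from one group to the other. Also $|\zeta_i(z)-\zeta_i(E)|\le Cq\rho^{15/4}$. Hence:
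\begin{equation}\label{sep}
\parbox{0.82\textwidth}{for $z\in D^+$, the roots of $P$ inside the unit circle are within $\rho^3$ of $Z_+$, and those outside are within $\rho^3$ of $Z_-$.}
\end{equation}

\emph{Step 3. Absorbing potentials.} Put $A_0=17(\nu+2)(4\nu+12)$ and
\[
K=s^{-1/(17m)},\qquad\lambda=K^{-1/(\nu+2)},\qquad\omega=\rho^{2\nu+6}.
\]
The assumptions on $s$ give $\lambda\le\omega^2$ and $h_q\le K^{-16}$.

For $\xi\in\C$ let $d_\pm(\xi)=\dist(e^{i\Re\xi},Z_\pm)$. Let $w_\pm$ be the convolution of the indicator function of $\{\xi\in\R:d_\pm(\xi)<\rho^2/4\}$ with the Gaussian of variance $\lambda^2$. Then $w_\pm\ge0$ on $\R$. For $|\Im\xi|\le\lambda$ we have $|w_\pm|\le2$ and
\begin{equation}\label{tails}
|w_\pm-1|\le e^{-1/\lambda}\ \text{ if }d_\pm\le\tfrac18\rho^2,\qquad
|w_\pm|\le e^{-1/\lambda}\ \text{ if }d_\pm\ge\tfrac38\rho^2 .
\end{equation}
We also write $w_\pm$ for the series $\sum_l\hat w_\pm(l)U_{(ql,0)}$, where $|\hat w_\pm(l)|\le e^{-\lambda^2l^2/2}$. Its Bloch matrix is the scalar $w_\pm(q\theta)$. Put
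\[
b_+=a-i\omega w_-,\qquad b_-=a-i\omega w_+,\qquad b_0=a-i\omega(w_++w_-).
\]
Put also $y_\pm=(\pm\lambda/q,0)$ and $y_0=0$.

We claim that for $z\in D^+$ and $*\in\{+,-,0\}$ the series $b_*^{y_*}$ is invertible for the parameter $\alpha'$, with inverse of norm at most $K$. Here $\xi=q\theta$ has $|\Im\xi|\le\lambda$, and there are three cases.
\begin{itemize}
\item Both $d_\pm(\xi)>\rho^2/8$. By \eqref{PM} and \eqref{sep}, $\|M^{-1}\|\le\rho^{-2\nu-1}$. So perturbations of size $4\omega$ do not affect invertibility.
\item $d_+(\xi)\le\rho^2/8$. By \eqref{tails}, the matrices of $b_-$ and $b_0$ have imaginary part $\le-\omega/2$. The matrix of $b_+$ is $M+O(e^{-1/\lambda})$, and it is evaluated on $|\zeta|=e^\lambda$. By \eqref{sep}, all roots of $P$ are at distance $\ge\lambda$ from such $\zeta$. So $\|M^{-1}\|\le\lambda^{-\nu-1}$.
\item $d_-(\xi)\le\rho^2/8$. This is symmetric to the previous case.
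\end{itemize}
This proves the claim.

We now return to the parameter $\alpha$. By Lemma~\ref{A2}, the three series $b_*^{y_*}$ are invertible for $z$ in $\mathcal O=D^+\cup D(E,K^{-13}/2)$. The inverses have norms at most $K^{10}$ and coefficients at most $2K^{10}e^{-|n|_1K^{-13}}$. Therefore the functions
\[
\psi_*(z)=\tau\big((b_*^{y_*})^{-1}(a')^{y_*}\big)
\]
are holomorphic and $O(K^{10})$ in $\mathcal O$.

In $D^+$ the $b_\pm$ themselves are invertible, by \eqref{diss} and because $w_\pm\ge0$. For $y$ between $0$ and $y_\pm$ we have $\|b_\pm^y-a\|\le C\omega\le C\rho^6$. So for $z$ near $E+i\rho^5/2$ the points $0$ and $y_\pm$ lie in one chamber of $b_\pm$. Hence $\psi_\pm=\tau(b_\pm^{-1}a')$ there. By the identity theorem this holds in all of $D^+$.

\emph{Step 4. Factorization.} Since $b_\pm=b_0+i\omega w_\pm$, we have
\[
b_+b_0^{-1}b_-=a+e,\qquad e=-\omega^2w_+b_0^{-1}w_- .
\]
On $\ell^2(\Z)$ the series $w_\pm$ acts as multiplication by $w_\pm(q\theta+jq\alpha)$, and $q\alpha\equiv\pm h_q$ modulo $2\pi$. By \eqref{tails}, up to errors $e^{-1/\lambda}$, the two functions are supported on sets of sites at distance at least $\rho^2/(4h_q)\ge K^{15}$ from each other. The decay of the coefficients of $b_0^{-1}$ then gives $\|e\|\le e^{-1/(2\lambda)}$ in $\mathcal O$. By Cauchy's estimate, $\|e'\|\le CK^{13}e^{-1/(2\lambda)}$ in $D(E,K^{-13}/4)$.

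Take the trace of the logarithmic derivative of the factorization. In $D^+$ we get
\[
\tau\big((a+e)^{-1}(a'+e')\big)=\psi_++\psi_--\psi_0=:\psi .
\]
The number $s$ is a fixed power of $\lambda$, and $s\le K^{-14}$. So by \eqref{diss}, $|g-\psi|\le s$ in $D(E+is,s/2)$. Cauchy's estimates give
\[
|g(E+is)|+|g'(E+is)|\le CK^{23}\le s^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Matching of the scales}\label{ss:match}
We now prove Theorem~\ref{ac}. Fix, in this order,
\[
m=2500\nu,\qquad\eps=\min\Big(\eps_0,\frac{c_1}{10A_0m}\Big),\qquad\kappa=\frac{\eps}{20\nu}.
\]
For the successive denominators $q_n$ put
\[
\rho_n=e^{-\eps q_n},\qquad s_n=e^{-c_1q_n},\qquad t_n=\min(q_{n+1}^{-m},s_n)^{1/10}.
\]
Note that $t_n\le s_n^{1/10}\le\rho_n^{A_0m}$.

Let $\mathcal N_n$ be the set of $E\in I$ with $\dist(E,\Sigma_{q_n}')<\rho_n$. By Corollary~\ref{holder}, $\mu(\mathcal N_n)\le Cq_n^2\rho_n^\chi$. For $E\in I\setminus\mathcal N_n$ we have
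\[
\mu[E-t_n,E+t_n]\le Ct_n^\chi .
\]
If $t_n=s_n^{1/10}$, this is Corollary~\ref{holder}. If $t_n=q_{n+1}^{-m/10}$, it follows from Proposition~\ref{long} and \eqref{mug}.

Let $\mathcal N'_n$ be the set of $E\in I\setminus\mathcal N_n$ with $\dist(E,\Sigma_{q_{n+1}})<t_n$. Then
\[
\mu(\mathcal N_n')\le Cq_{n+1}^4t_n^\chi\le C/q_{n+1}.
\]
By the Borel--Cantelli lemma, $\mu$-almost every $E\in I$ lies outside $\mathcal N_n\cup\mathcal N'_n$ for all large $n$.

Take such an $E$, and let $s_{n+1}\le s\le s_n$. If $s\ge q_{n+1}^{-m}$, Proposition~\ref{long} with $q=q_n$ gives $|g'(E+is)|\le s^{-1/2}$. Otherwise $s\le t_n^{10}$, and Proposition~\ref{short} with $q=q_{n+1}$ gives
\[
|g'(E+is)|\le Cq_{n+1}^4t_n^{-2}\le t_n^{-3}\le s^{-1/2}.
\]
Hence $g(E+is)$ stays bounded as $s\to0$. By \eqref{mug}, $\mu$ has a finite upper derivative at $\mu$-almost every point of $I$. So $\mu$ is absolutely continuous on $I$. \qed

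\section{Absence of degenerate energies}\label{s5}

Here $\eta$ is arbitrary. Fix $k_0\in\Gamma^*\setminus\{0\}$, put $\hat k=k_0/|k_0|$, and let $k$ run over $\mathbb Nk_0$. Put $w(k)=|k|^r$ if $\BB=C^r$, and $w(k)=e^{\sigma|k|}$ if $\BB=C^\omega_\sigma$. Write $e_k=e^{ik\cdot x}$ and $Z=\Pi_1+i\Pi_2$. Then $H_0=Z^*Z+B=ZZ^*-B$. Let $P_0$ be the projection onto the lowest Landau level $\ker Z$.

We use the standard decomposition of $L^2(\R^2)$ into a cyclotron factor, on which $\Pi$ acts, and a guiding center factor. In it, $e_k$ is a tensor product of two Weyl operators, and $\|P_0e_lP_0\|=e^{-|l|^2/4B}$ for $l\in\Gamma^*$.

\subsection{Large complex quasimomenta}
\begin{lemma}\label{grushin}
There is a function $\eps(k)\to0$, independent of $V$ and $E$, with the following property. For $V\in\BB$, $E\in\R$ and large $k$, there is an operator $\mathcal E_k$ on $\ran P_0$ such that
\[
w(k)\,\|\mathcal E_k-P_0Ve_kP_0\|\le C_{V,E}\,\eps(k),
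\]
and such that $E$ is non-degenerate if $\mathcal E_k$ is invertible.
\end{lemma}
\begin{proof}
Let $\varkappa=\frac12(k_1+ik_2)(1,-i)\in\C^2$ and $V'=V+B-E$. Then
\[
(\Pi-\varkappa)^2+V-E=L+V',\qquad L=Z^*e_kZe_{-k}.
\]
This operator is unitarily equivalent to $H_{V,y}-E$ with $y=-\Im\varkappa$. Put $\varrho=Z^*(ZZ^*)^{-1}$ and $G=e_k\varrho\,e_{-k}\varrho^*$. Then
\[
LG=1-P_0,\qquad GL=1-e_kP_0e_{-k}.
\]
So $(L+V')u=f$ holds if and only if $P_0(f-V'u)=0$ and $u=G(f-V'u)+e_kv$ for some $v\in\ran P_0$. Suppose that $\|GV'\|<1$. Then $L+V'$ is invertible as soon as the operator
\[
\mathcal E_k=P_0V'(1+GV')^{-1}e_kP_0=P_0V'e_kP_0-P_0Xe_kP_0
\]
is invertible, where $X=V'GV'(1+GV')^{-1}$.

For an operator $Y$ write $Y(t)=\mathcal U_tY\mathcal U_{-t}$, where $\mathcal U_t=e^{it\hat k\cdot\Pi}$. Then $V'(t)=V'(\cdot+t\hat k)$ and $Z(t)=Z+ct$ with a constant $c$. On the cyclotron factor, $(Z+ct)(Z^*+\bar ct)$ is an entire family with compact resolvent. Its spectrum depends only on $\Im t$, and it is invertible for real $t$. By the analytic Fredholm theorem it is invertible for all $t$. So $\varrho(t)$ and $\varrho^*(t)$ extend to entire families of compact operators on that factor.

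Weyl operators tend weakly to zero as $k\to\infty$. Hence
\[
\|G(t)\|=\|\varrho(t)e_{-k}\varrho^*(t)\|\to0
\]
uniformly for bounded $t$. Let $\eps(k)$ be the supremum of this norm over $|t|\le1$ in the case of $C^r$, and over $|t|\le\sigma$ in the analytic case, plus $w(k)e^{-|k|^2/16B}$. The added term accounts for $V'-V$.

The function $t\mapsto\mathcal U_tP_0$ is entire, and
\[
e^{-it|k|}P_0Xe_kP_0=P_0\,\mathcal U_{-t}X(t)e_k\,\mathcal U_tP_0 .
\]
Differentiate this identity $r$ times at $t=0$, or continue it to $t=i\sigma$. In both cases we get $w(k)\|P_0Xe_kP_0\|\le C_{V,E}\,\eps(k)$.
\end{proof}

\subsection{Proof of Theorem~\ref{typ}(a)}
For $V\in\BB$ the numbers
\[
S_V(k)=w(k)\sum_{l\in\Gamma^*}|\hat V(l-k)|e^{-|l|^2/4B}
\]
bound $w(k)\|P_0Ve_kP_0\|$. They are square summable over $\mathbb Nk_0$. This follows from Young's inequality and Parseval's identity, applied to the derivatives of $V$ or to $V(\cdot+i\sigma\hat k)$.

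Choose sets $\mathcal K_j\subset\mathbb Nk_0$ of $16^j$ points. We require that $\eps(k)\le4^{-j}$ on $\mathcal K_j$, and that each vector in $\mathcal K_{j+1}$ is at least twice as long as each vector in $\mathcal K_j$. Pick $k_j\in\mathcal K_j$ independently and uniformly, and put
\[
W=\sum_j2^{1-j}\cos(k_j\cdot x)/w(k_j).
\]
The law of $W$ has compact support in $\BB$, and $w(k_j)P_0We_{k_j}P_0=2^{-j}P_0+O(4^{-j})$.

For fixed $V$ the mean of $S_V(k_j)^2$ is $O(16^{-j})$. So almost surely $S_V(k_j)=o(2^{-j})$. Then for the potential $V+W$ and for every $E$ we have
\[
2^jw(k_j)\,\mathcal E_{k_j}\to P_0 ,
\]
so no energy is degenerate. Thus the potentials with a degenerate energy in $[-R,R]$ form a shy set. This set is closed, because non-degeneracy is an open condition on $(E,V)$. \qed

\section{Critical energies are exceptional}\label{s6}

Let $\eta$ be irrational. We absorb the energy into the potential and take $z=0$.

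\subsection{Analytic equations for criticality}
Fix a reduction for each $R\in\mathbb N$. Let $O\subset\BB$ be an open ball on which $\|V\|_\infty<R$ and $H_{V,y}$ is invertible, for some fixed $|y|<R$. Near $y$ the function $F=F(V,\cdot)$ of Lemma~\ref{convex} is affine. Let $c_y(V)$ be the value of this affine function at the origin. It is real analytic on $O$.

The operators $\RR_y$ and $\RR_y^*=\RR_{-y}$ map $L^2$ boundedly into the bounded continuous functions. So $\RR_yJ_y(a^y)^{-1}J_{-y}^*\RR_y$ has a bounded continuous kernel. This kernel is a $C^1$ function of $V$, with the supremum norm on both sides. We write it as $e^{y\cdot(x-x')}Q_y(x,x')$. Then $Q_{-y}(x,x')=\overline{Q_y(x',x)}$, and $Q_y(x,x)$ is periodic.

The derivative of $F$ in a direction $W\in\BB$ is $\Re\tau((a^y)^{-1}(J^*\RR W\RR J)^y)$. It is locally constant in $y$, so the slope of $F$ does not depend on $V$. Hence
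\begin{equation}\label{dc}
dc_y(V)\,W=\Re\int_\Omega W(x)Q_y(x,x)\,dx .
\end{equation}

Put $\Pi'=(-i\partial_1'-Bx_2',-i\partial_2')$ and $H_V'=\Pi'^2+V(x')$. This is the transpose of $H_V$, acting in the variable $x'$. We call a continuous kernel $K(x,x')$ a \emph{bisolution} if $H_VK=H_V'K=0$. By \eqref{wood}, $Q_y-Q_{y'}$ is the difference of two Green functions of $H_V$, so it is a bisolution. By the second line of \eqref{wood}, it is nonzero when $y$ and $y'$ lie in different chambers.

Let $\mathcal F$ be the family of all functions $c_y-c_{y'}:O\to\R$ that are not identically zero. Here $R\in\mathbb N$, the points $y,y'$ are rational, and $O$ runs over a countable base of balls. This family is countable.

\begin{prop}\label{crit}
If $0$ is a critical energy for $V_0\in\BB$, then $f(V_0)=0$ for some $f\in\mathcal F$.
\end{prop}
\begin{proof}
Take small nonzero points $p_1,p_2$ on two different lines of the amoeba. Choose $\eps>0$ with
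\[
|p_1\cdot x|+|p_2\cdot x|\ge3\eps|x|\qquad(x\in\R^2).
\]
Choose rational $y_i,y_i'$ within $\eps$ of $p_i$, in the two sectors adjacent to $p_i$. By convexity these sectors lie in different chambers. Let $O\ni V_0$ be a small ball from the base, and put $f_i=c_{y_i}-c_{y_i'}$. The function $F(V_0,\cdot)$ is continuous at the common vertex of the sectors, so $f_i(V_0)=0$. We assume that $f_1$ and $f_2$ both vanish on $O$, and derive a contradiction.

Put $D_i=Q_{y_i}-Q_{y_i'}$. By \eqref{dc}, the bisolution $D_i+Q_{-y_i}-Q_{-y_i'}$ vanishes on the diagonal for all $V\in O$. By Lemma~\ref{A3} it is zero. So $D_i$ obeys the exponential bounds of both $\pm p_i$:
\begin{equation}\label{twosided}
|D_i(x,x')|\le C\exp\big(-|p_i\cdot(x-x')|+\eps|x-x'|\big).
\end{equation}
Its derivative in a direction $W$ obeys the same bound with the factor $\|W\|_\infty$. Choose points $x^{(i)}$ such that $u_i=D_i(\cdot,x^{(i)})$ is nonzero for $V=V_0$.

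Fix $\beta\in\Gamma$ and put $u=T_\beta u_1$. Let $\dot u$ be its derivative in a direction $W$. Then $H_V\dot u=-Wu$ and $H_Vu_2=0$. By \eqref{twosided} and interior elliptic estimates, the products of $u$ and $\dot u$ with $u_2$ and $\Pi u_2$ decay exponentially in local $L^1$ norms. So we may integrate by parts:
\[
\int_{\R^2}Wu\,\overline{u_2}=-\int_{\R^2}(H_V\dot u)\,\overline{u_2}=0\qquad(W\in\BB).
\]
This says that the bisolution
\[
K(x,x')=\sum_{\gamma\in\Gamma}(T_\gamma T_\beta u_1)(x)\,\overline{(T_\gamma u_2)(x')}
\]
vanishes on the diagonal for all $V\in O$. The series and its derivative in $V$ converge locally uniformly, by \eqref{twosided}. So Lemma~\ref{A3} gives $K=0$. Applying $T_\beta^{-1}$ in the variable $x$, we get
\[
\sum_{\gamma\in\Gamma}e^{\pm iB\gamma\wedge\beta}(T_\gamma u_1)(x)\,\overline{(T_\gamma u_2)(x')}=0\qquad\text{for all }\beta\in\Gamma .
\]
Since $\eta$ is irrational, the characters $\gamma\mapsto e^{\pm iB\gamma\wedge\beta}$ are dense in the dual group of $\Gamma$. The series converges absolutely, so each of its terms vanishes. Thus $u_1(x)\overline{u_2(x')}\equiv0$, which is false for $V=V_0$.
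\end{proof}

\subsection{Proof of Theorem~\ref{typ}(b)}
The zero set $\mathcal Z_f$ of any $f\in\mathcal F$ is negligible. Indeed, at each of its points some directional derivative $\partial_W^lf$ is nonzero. In a small closed ball around this point, every line parallel to $W$ meets $\mathcal Z_f$ in at most $l$ points. So this part of $\mathcal Z_f$ is closed and shy, and countably many such balls cover $\mathcal Z_f$.

Let $V$ lie outside the negligible set $\bigcup_{f\in\mathcal F}\bigcup_{E\in\mathbb Q}(\mathcal Z_f+E)$. For each $f$, the function $E\mapsto f(V-E)$ is analytic on an open interval, possibly empty, and has no rational zeros. So it has at most countably many zeros. By Proposition~\ref{crit}, every critical energy of $H_V$ is a zero of one of these functions. \qed

\section{Discussion}

By Theorem~\ref{main}, for a typical potential the spectrum has positive Lebesgue measure in every open interval that meets it. This is compatible with a Cantor structure. It also does not conflict with the results for symmetric models. If $V$ is invariant under the rotation by $\pi/2$, then so is the amoeba, and there are no drift energies.

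Three things are not proved here. We say nothing about the spectral type on the critical set of an exceptional potential. The exceptional set depends on $B$, so a typical potential is shown to work for any prescribed countable set of fields, but not for all fields at once. Finally, we expect that in the interior regimes of \cite{BDP} the drift vector defined here coincides with the classical one for small $h$ and $\varepsilon$, but we have not verified this.

\appendix
\section{Three auxiliary lemmas}

\begin{lemma}\label{A1}
Let $P(w,z)\not\equiv0$ be a polynomial of degree at most $d$ in each variable. There is a set $\Sigma\subset\C$ of at most $Cd^2$ points with the following property. In every disc $D(E,t)$ disjoint from $\Sigma$ we have
\[
P=c(z)\,w^m\prod_i\big(w-w_i(z)\big),
\]
where $c$ and the $w_i$ are holomorphic and have no zeros. Moreover, $|c'/c|$ and $|w_i'/w_i|$ are at most $Cd/t$ in $D(E,t/2)$.
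\end{lemma}
\begin{proof}
Regard $P$ as a polynomial in $w$. Let $\Sigma$ consist of the zeros of its highest and lowest nonzero coefficients and of the discriminant of its square-free part. The factorization and the bound for $c$ follow at once.

Suppose that $w_i$ takes a value $w_0$ more than $d$ times. Then the irreducible factor of $P$ that vanishes on this branch vanishes on $w=w_0$, so $w_i$ is constant. For nonconstant $w_i$, the range of $\log w_i$ therefore contains no disc of radius greater than $\pi d$. Bloch's theorem gives the bound.
\end{proof}

\begin{lemma}\label{A2}
Let $K$ be large and let $\sum|b_n|e^{|n|_1/K}\le K$. Suppose that $b$ is invertible for the parameter $\alpha'$, with inverse of norm at most $K$. Let
\[
|\alpha-\alpha'|\le K^{-16},\qquad\sum|b_n-\tilde b_n|e^{|n|_1/K}\le K^{-12}.
\]
Then $\tilde b$ is invertible for the parameter $\alpha$, and
\[
\|\tilde b^{-1}\|\le K^{10},\qquad|(\tilde b^{-1})_n|\le2K^{10}e^{-|n|_1K^{-13}} .
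\]
\end{lemma}
\begin{proof}
We have $\|b^y-b\|\le CK^2|y|_\infty$ for $|y|_\infty\le1/(2K)$. So for the parameter $\alpha'$ we have $\|(b^y)^{-1}\|\le2K$ when $|y|_\infty\le K^{-4}$. The inverse series $d$ then satisfies $|d_n|\le2Ke^{-|n|_1K^{-4}}$. Hence
\[
\sum|d_n|\le CK^9,\qquad\sum|n||d_n|\le CK^{13}.
\]
By \eqref{prod}, for the parameter $\alpha$,
\[
\|\tilde bd-1\|\le CK^{15}|\alpha-\alpha'|+CK^{-3}\le\tfrac12 .
\]
This gives the bound on the norm. Repeating the first step for $\tilde b$ and $\alpha$, with $|y|_\infty\le K^{-13}$, gives the bound on the coefficients.
\end{proof}

\begin{lemma}\label{A3}
Let $O\subset\BB$ be an open ball and let $K_V$, $V\in O$, be bisolutions. Assume that on each compact subset of $\R^4$ the map $V\mapsto K_V$ is $C^1$ in the uniform norm, with $|dK_V\,W|\le C\|W\|_\infty$. If $K_V(x,x)=0$ for all $V$ and $x$, then $K_V=0$ for all $V$.
\end{lemma}
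\begin{proof}
By density we may assume that $V$ is a trigonometric polynomial. Then $K=K_V$ is real analytic, since $H+H'$ is elliptic in $\R^4$. We write $[\,\cdot\,]$ for the restriction to the diagonal.

\emph{Step 1. Perturbations of high frequency.} For $\xi\in\Gamma^*\setminus\{0\}$, let $\dot K$ be the derivative of $K$ in the direction $e^{i\xi\cdot x}$, defined by complex linearity. It is locally bounded, uniformly in $\xi$, and
\[
H\dot K=-e^{i\xi\cdot x}K,\qquad H'\dot K=-e^{i\xi\cdot x'}K,\qquad[\dot K]=0 .
\]
Fix a large $M$ and put
\[
p=-\sum_{j<M}|\xi|^{-2j-2}(-2\xi\cdot\Pi-H)^jK .
\]
Define $p'$ in the same way with $\Pi'$ and $H'$. Let $S=\dot K-e^{i\xi\cdot x}p-e^{i\xi\cdot x'}p'$. Then $S$ is locally bounded, and $(H+H')S$ is bounded in $C^M_{\rm loc}$, uniformly in $\xi$. By elliptic regularity, $S$ is bounded in $C^M_{\rm loc}$.

It follows that $[p+p']=-e^{-i\xi\cdot x}[S]$ is $O(|\xi|^{-M})$ as a distribution. Replace $\xi$ by its large multiples. We see that every homogeneous term of $[p+p']$ of degree $>-M$ in $\xi$ vanishes. After multiplication by $-|\xi|^{2n+2}$, the term of degree $-n-2$ becomes a polynomial in $\xi$ of the form
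\[
\big[(-2\xi\cdot\Pi)^nK+(-2\xi\cdot\Pi')^nK\big]+(\xi_1^2+\xi_2^2)\,(\cdots).
\]
It vanishes on $\Gamma^*\setminus\{0\}$, so it vanishes for all complex $\xi$. Take $\xi=(1,i)$ and put
\[
Z=\Pi_1+i\Pi_2,\qquad Z'=\Pi_1'+i\Pi_2',\qquad m_{ij}=[Z^iZ'^jK].
\]
Since $M$ is arbitrary, we obtain
\begin{equation}\label{mom}
m_{n0}+m_{0n}=0\qquad\text{for all }n\ge0 .
\end{equation}

\emph{Step 2. The role of the magnetic field.} We show by induction on $n=i+j$ that all $m_{ij}$ vanish. The case $n=0$ is the hypothesis. For every smooth kernel $L$ we have $[(\Pi+\Pi')L]=-i\nabla[L]$. So with $\mathsf d=-i(\partial_1+i\partial_2)$,
\[
\mathsf d\,m_{ij}=m_{i+1,j}+m_{i,j+1}.
\]
Suppose that $m_{ij}=0$ for $i+j<n$. Then $m_{n-j,j}=(-1)^jf$ for some function $f$. If $n$ is even, \eqref{mom} gives $f=0$.

Let $n=2l-1$. The functions $(-1)^jm_{2l-j,j}$, $0\le j\le2l$, form an arithmetic progression with difference $-\mathsf df$. By \eqref{mom} its first and last terms add up to zero. So the middle term vanishes: $m_{ll}=0$.

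Put $Y=\Pi_1-i\Pi_2$ and $Y'=\Pi_1'-i\Pi_2'$. From $YZ=\Pi^2-B$, $ZY-YZ=2B$ and $HK=0$ we get
\[
YZ^lK=-(V+nB)Z^{l-1}K+\sum_{i<l-1}c_i(x)Z^iK .
\]
The same formula holds for the primed operators, with $-B$ in place of $B$. Hence
\[
0=-i(\partial_1-i\partial_2)m_{ll}=-(V+nB)m_{l-1,l}-(V-nB)m_{l,l-1}=-2nB\,m_{l-1,l}.
\]
Since $B\ne0$, we get $f=0$, and the induction is complete.

Thus $[Z^nK]=0$ for all $n$. The same argument with $\xi=(1,-i)$ gives $[Y^nK]=0$ for all $n$. Suppose that the analytic solution $u=K(\cdot,x')$ of $Hu=0$ is nonzero. Its lowest Taylor term at $x'$ is a nonzero harmonic polynomial, say of degree $n$. Then $Z^nu(x')$ or $Y^nu(x')$ is nonzero, which is a contradiction.
\end{proof}

\end{document}
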